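\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\gP}{\mathfrak{g}_P}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\pt}[1]{[\![#1]\!]}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Boundedness and compactness for the Vafa--Witten equations with arbitrary compact structure group}
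\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Vafa--Witten equations on a closed four-manifold for an arbitrary compact structure group. We show that the extra fields of a sequence of solutions are uniformly bounded if, on one open set, the connections have a weak $L^2$ limit which is not locally reducible. No assumption is made on the curvature. We also bound the extra field of any solution by the logarithm of a local measure of its irreducibility, and show that the logarithm is optimal. Both results come from an extension of Taubes' compactness theorem to all compact groups: unbounded extra fields, once normalized, subconverge uniformly up to conjugation to a multi-valued harmonic self-dual two-form whose singular set has Hausdorff dimension at most two.
\end{abstract}

\section{Introduction}

Let $X$ be a closed, connected, oriented Riemannian four-manifold, let $G$ be a compact Lie group, and let $P\to X$ be a principal $G$-bundle. We fix an embedding $G\subset U(n)$. The equations of Vafa and Witten \cite{VW}, for a connection $A$ on $P$ and a form $B\in\Omega^+(X,\gP)$, are
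\begin{equation}\label{VW}
d_A^*B=0,\qquad F_A^++\tfrac18[B.B]=0 .
\end{equation}
The original equations contain a third field, a section of $\gP$. It decouples on a closed manifold \cite{Ma}, and we omit it. All solutions in this article are smooth.

The field $B$ need not be bounded, and this is the main obstacle to compactifying the moduli space. Mares \cite{Ma} proved that if $\|B_i\|_{L^2}$ is bounded, then a subsequence of solutions $(A_i,B_i)$ converges smoothly, up to gauge, away from the finitely many points where the curvature concentrates. Tanaka found a criterion for such a bound.

\begin{theorem}[\cite{Tan}]\label{th:tanaka}
Let $G$ be $SU(2)$ or $SO(3)$, and let $(A_i,B_i)$ be solutions of \eqref{VW} whose curvatures do not concentrate anywhere in $X$. Pass to a subsequence for which $A_i$ converges weakly in $L^2_1(X)$ up to gauge. If the limit is not locally reducible, then $\|B_i\|_{L^2}$ is bounded along a subsequence, which converges smoothly up to gauge.
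\end{theorem}

We remove the restriction on the group and the hypothesis on the curvature, we localize the remaining hypothesis, and we give an optimal quantitative form of the bound. We use the following notions.

\begin{definition}
A connection $A$ of class $L^2_{\rm loc}$ over an open set $U\subset X$ is \emph{locally reducible} if every point of $U$ has a neighbourhood carrying a non-zero $L^2_1$ section $\sigma$ of $\gP$ with $\nabla_A\sigma=0$. For a smooth pair $(A,B)$ and small $\rho>0$, put
\[
\mu_{U,\rho}(A,B)=\inf_{D,\sigma}\big(\|\nabla_A\sigma\|_{L^2(D)}+\|[B,\sigma]\|_{L^2(D)}\big),
\]
where $D\subset U$ is a geodesic ball of radius $\rho$ and $\sigma$ is a smooth section of $\gP|_D$ with $|\sigma|\equiv1$.
\end{definition}

Thus $\mu_{U,\rho}$ measures how far $(A,B)$ is from having an infinitesimal stabilizer on a ball in $U$. Our main result is the following.

\begin{theorem}\label{th:main}
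Let $G$ be any compact Lie group and let $U\subset X$ be any non-empty open set.
\begin{enumerate}
\item[(a)] Let $(A_i,B_i)$ be solutions of \eqref{VW} on $P$. Suppose that, after gauge transformations over $U$, the connections $A_i|_U$ converge weakly in $L^2_{\rm loc}$ to a connection which is not locally reducible. Then
\[
\sup_i\big(\|B_i\|_{L^\infty(X)}+\|F_{A_i}\|_{L^2(X)}\big)<\infty .
\]
Hence a subsequence converges smoothly, up to gauge, outside a finite set, which is empty if the curvature does not concentrate.
\item[(b)] There are $\rho,C>0$, depending only on $X$, its metric, $G\subset U(n)$ and $U$, such that every solution of \eqref{VW} on every $G$-bundle satisfies
\[
\|B\|_{L^\infty(X)}\le C\Big(1+\log_+\frac1{\mu_{U,\rho}(A,B)}\Big).
\]
\item[(c)] The logarithm is optimal. On the product of a surface of genus at least two with a flat torus, there are $c>0$ and $SU(2)$ solutions $(A_t,B_t)$ with $\|B_t\|_{L^\infty}\to\infty$ such that, for every $U$ and every small $\rho$,
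$\|B_t\|_{L^\infty}\ge c\log(1/\mu_{U,\rho}(A_t,B_t))$ for large $t$.
\end{enumerate}
\end{theorem}

The proof of (a) also gives a topological criterion.

\begin{corollary}\label{cor}
Suppose that $b^+=0$ for every connected covering of $X$ of degree at most $n$. Then, for solutions of \eqref{VW} on $P$, the norms $\|B_i\|_{L^\infty}$ are bounded if and only if the norms $\|F_{A_i}\|_{L^2}$ are bounded.
\end{corollary}

These results follow from Theorem \ref{th:cpt}, which describes all sequences with $r_i=\|B_i\|_{L^2}\to\infty$. The closest earlier work is that of Taubes \cite{Tau}. For $SU(2)$ and $SO(3)$, he showed that a subsequence of $B_i/r_i$ converges to a $\Z/2$ harmonic two-form, with no hypothesis on the curvature. For these two groups, part (a) can also be deduced from his theorem by the argument of Section \ref{sec:main}. The decay he obtains away from the singular set has the form $\exp(-c\sqrt{r_i})$, whereas (b) needs $\exp(-cr_i)$. Higher rank has been treated on K\"ahler manifolds by He \cite{He} and Chen \cite{Ch}, using holomorphic spectral data and estimates going back to Mochizuki \cite{Mo} for Riemann surfaces. As far as we know, Theorem \ref{th:cpt} and part (a) are new in higher rank on Riemannian four-manifolds, and (b) is new there even for $SU(2)$. We make no claim that the connections converge when $r_i\to\infty$, and the constants in (b) are obtained by compactness.

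We finish by explaining the method. As in \cite{Tau}, we use the first order equation $d_A^*B=0$ to avoid estimating $F_A^-$. The main new step is Proposition \ref{prop:eps}: if $B/\|B\|_{L^2}$ is $L^2$-close on a ball to the conjugacy class of a commuting triple of matrices, then it is uniformly close to it on a smaller ball. The eigenvalues of the triple may have any multiplicities. This gives uniform convergence to a multi-valued form in the sense of Almgren \cite{Al,DS}. The limit minimizes a quadratic energy, so Stuvard's regularity theorem \cite{St} applies to it. The corresponding minimizing property of $\Z/2$ harmonic spinors appears in work of Li, Parise and Zhang \cite{LPZ}.

Section \ref{sec:eq} contains preliminaries. In Section \ref{sec:main} we state Theorem \ref{th:cpt} and deduce parts (a) and (b) from it, and in Section \ref{sec:cpt} we prove it. Appendix \ref{app:A} establishes an energy identity, and Appendix \ref{app:B} proves (c).

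\section{The Vafa--Witten equations on four-manifolds}\label{sec:eq}

\paragraph{Notation.}
We write $D_\rho(x)$ for geodesic balls and $\Delta=-d^*d$ on functions. Let $E=P\times_G\C^n$, so that $\gP\subset\mathfrak u(E)$, with the inner product $\operatorname{Re}\operatorname{tr}(\xi\eta^*)$. The orthogonal projection $\pr:\mathfrak u(E)\to\gP$ is parallel for every connection on $P$, and it commutes with $\ad\xi$ for $\xi\in\gP$.

A local orthonormal frame $\omega_1,\omega_2,\omega_3$ of $\Lambda^+$ determines orthogonal complex structures $J_1,J_2,J_3$ on $T^*X$. We choose it so that $J_jJ_k=-\delta_{jk}+\sum_l\epsilon_{jkl}J_l$. Components in this frame are denoted by subscripts $j,k,l$. The operator
\[
\cD\beta=\sum_lJ_l(\nabla\beta)_l
\]
is $\pm\sqrt2\,d_A^*$. On ordinary self-dual forms, $\cD^*\cD=\nabla^*\nabla+\cR$, where $\cR$ is a symmetric endomorphism of $\Lambda^+$ determined by the Riemann curvature.

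\paragraph{Equations.}
For $\beta\in V:=\mathfrak u(n)^3$, put
\[
q(\beta)=\sum_{j,k}|[\beta_j,\beta_k]|^2,\qquad \cN(\beta)=-\sum_j(\ad\beta_j)^2\beta .
\]
Then $\cN$ is the gradient of $q/4$. Let $(A,B)$ solve \eqref{VW} with $B\neq0$, and put $r=\|B\|_{L^2}$ and $\beta=B/r$. The Weitzenb\"ock formula gives
\begin{equation}\label{eq:second}
\cD\beta=0,\qquad \nabla^*\nabla\beta+r^2\cN(\beta)+\cR\beta=0,\qquad |F_A^+|^2=c_1r^4q(\beta),
\end{equation}
where $\nabla=\nabla_A$ and $c_1>0$ is universal. See \cite{Ma} and \cite[(2.1)]{Tau}; the computation is the same for every $G$. Here we have multiplied $B$ by a universal constant to make the coefficient of $r^2\cN$ equal to one. We put
\[
e=1+|\nabla\beta|^2+r^2q(\beta).
\]
Pairing \eqref{eq:second} with $\beta$ yields
\begin{equation}\label{eq:bochner}
\tfrac12\Delta|\beta|^2=e-1+\langle\cR\beta,\beta\rangle .
\end{equation}
Thus $\Delta|\beta|^2\ge-C|\beta|^2$, and the mean value inequality bounds $|\beta|$. Integrating \eqref{eq:bochner} against the Green's function of $1-\Delta$, we obtain a constant $M$, depending only on the metric, with
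\begin{equation}\label{eq:apriori}
|\beta|\le M,\qquad \int_Xe\le M,\qquad \int_X\frac{e}{\dist(x,\cdot)^2}\le M\quad\text{for all }x\in X .
\end{equation}

\paragraph{Commuting triples.}
Call $T\in V$ \emph{commuting} if $q(T)=0$. Put $(L_Tb)_{jk}=[T_j,b_k]-[T_k,b_j]$ for $T,b\in V$. If $T$ is commuting, then the operators $\ad T_l$ are skew and commute, while the $J_l$ are skew and anticommute. Expanding the squares therefore gives, for $a\in T_x^*X\otimes\mathfrak u(n)$ and $b\in V$,
\begin{gather}
\Big|\sum_lJ_l[a,T_l]\Big|^2=\sum_l|[a,T_l]|^2,\label{eq:alg1}\\
\tfrac12|L_Tb|^2+\Big|\sum_l[T_l,b_l]\Big|^2=\sum_{j,k}|[T_j,b_k]|^2.\label{eq:alg2}
\end{gather}

A commuting triple has the form $T=\ii\sum_sp_s\otimes\pi_s$, where the joint eigenvalues $p_s\in\R^3$ are distinct and the $\pi_s$ are mutually orthogonal projections, of ranks $n_s$. Its $U(n)$-orbit is determined by its \emph{spectrum} $\sum_sn_s\pt{p_s}$, an unordered $n$-tuple of points of $\R^3$. If $S,T$ are diagonal with entries $\ii S^s$, $\ii T^t$, and $z\in U(n)$, then
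\[
|S-zTz^{-1}|^2=\sum_{s,t}|z_{st}|^2|S^s-T^t|^2 .
\]
By Birkhoff's theorem on doubly stochastic matrices, this is minimized by a permutation matrix (the Hoffman--Wielandt argument). So the distance between commuting orbits is Almgren's distance between their spectra. We identify such orbits with their spectra.

\paragraph{Multi-valued forms.}
An \emph{$n$-valued form} $v$ assigns to $x\in X$ an unordered $n$-tuple in $\Lambda^+_x$. It is of class $L^2_1$ if, in local frames, the functions $\dist(v,T)$ are of class $L^2_1$, with gradients dominated by one $L^2$ function independent of the $n$-tuple $T$. We use two facts from \cite[Ch.~2 and 4]{DS} about such forms.
\begin{itemize}
\item They are approximately differentiable almost everywhere, with equal values having equal derivatives.
\item On a ball, for large $\lambda$, the form $v$ agrees with a $C\lambda$-Lipschitz $n$-valued form outside a set of measure $o(\lambda^{-2})$.
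\end{itemize}
Expressions such as $|v|^2$, $|\nabla v|^2$ and $|\cD v|^2$ are summed over the $n$ values.

\paragraph{Approximate eigenprojections.}
An orthogonal projection $\pi$ splits a matrix into an \emph{even} (block diagonal) part and an \emph{odd} part. We write this splitting as $\beta=\beta^0+b$.

\begin{lemma}\label{lem:proj}
Let $T$ be commuting, and let $p$ be a joint eigenvalue of multiplicity $m$. There is a smooth equivariant map $\pi_p$, from a neighbourhood of the orbit of $T$ to the orthogonal projections of rank $m$, such that the splitting defined by $\pi_p(\beta)$ satisfies
\begin{equation}\label{eq:slice}
\sum_l[\beta^0_l,b_l]=0 .
\end{equation}
If $\beta$ is commuting, then $\pi_p(\beta)$ projects onto the sum of the joint eigenspaces with eigenvalues near $p$.
\end{lemma}

\begin{proof}
We may assume $m<n$. Equation \eqref{eq:slice} says that $\pi$ is a critical point of the function $\pi\mapsto|[\pi,\beta]|^2=|b|^2$ on the Grassmannian. For $\beta=T$, the eigenprojection $\pi_T$ of $p$ is critical, with Hessian $2\sum_l|[\eta,T_l]|^2$ on odd $\eta$. This is at least $2\gamma^2|\eta|^2$, where $\gamma$ is the distance from $p$ to the other eigenvalues. By the implicit function theorem, for $\beta$ near $T$ there is a unique critical point near $\pi_T$, and it depends smoothly on $\beta$. The stabilizer of $T$ fixes $\pi_T$, so uniqueness gives the equivariant extension. It also gives the last assertion, since a projection commuting with $\beta$ is critical.
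\end{proof}

\section{Proof of Main Theorem \ref{th:main}}\label{sec:main}

We deduce parts (a) and (b) from the following compactness theorem.

\begin{theorem}\label{th:cpt}
Let $(A_i,B_i)$ be solutions of \eqref{VW} on $G$-bundles $P_i\to X$, with $r_i=\|B_i\|_{L^2}\to\infty$. Put $\beta_i=B_i/r_i$. After passing to a subsequence, the following hold.
\begin{enumerate}
\item[(i)] There is a H\"older continuous $n$-valued form $\nu$ of class $L^2_1$, with $\|\nu\|_{L^2}=1$, such that the distance from $\beta_i(x)$ to the orbit $\nu(x)$ tends to zero uniformly on $X$.
\item[(ii)] There are a closed set $Z$ of Hausdorff dimension at most $2$ and fixed multiplicities $n_s$ such that, near each point of $X\setminus Z$, we have $\nu=\sum_sn_s\pt{\nu_s}$ with smooth, closed, pointwise distinct self-dual forms $\nu_s$. The form $\nu$ does not vanish identically on any open set.
\item[(iii)] Let $x\in X$ and let $p$ be one of the values of $\nu(x)$. There are a ball $D$ centred at $x$ and $c>0$ such that, for large $i$, the projections $\pi_i=\pi_p(\beta_i)$ are defined on $D$ and satisfy
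\[
\|\nabla_{A_i}\pi_i\|_{L^2(D)}+\|[\beta_i,\pi_i]\|_{L^2(D)}\le\exp(-cr_i).
\]
\item[(iv)] $\|\nabla_{A_i}\beta_i\|_{L^2}\to\|\nabla\nu\|_{L^2}$ and $\|F^+_{A_i}\|_{L^2}=o(r_i)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:main}(b), assuming Theorem \ref{th:cpt}]
If (b) fails, there are solutions with
\begin{equation}\label{eq:contra}
Mr_i\ge\|B_i\|_{L^\infty}>i\Big(1+\log_+\frac{1}{\mu_{U,1/i}(A_i,B_i)}\Big).
\end{equation}
Then $r_i\to\infty$, and we apply Theorem \ref{th:cpt}. By (ii), there is $x\in U$ such that $\nu(x)$ has a value $p\ne0$, say of multiplicity $m$. Take $D$ and $\pi_i$ from (iii), and put $\tau_i=\pr(\ii\pi_i)$. Since $\beta_i$ takes values in $\mathfrak g_{P_i}$, we have
\[
\langle\tau_i,\beta_i\rangle=\langle\ii\pi_i,\beta_i\rangle .
\]
By (i), this self-dual form converges uniformly near $x$ to a continuous form with value $mp$ at $x$. After shrinking $D$, we thus have $D\subset U$ and $|\tau_i|\ge c'>0$ on $D$. For $\sigma_i=\tau_i/|\tau_i|$, it follows that
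\[
|\nabla_{A_i}\sigma_i|\le C|\nabla_{A_i}\pi_i|,\qquad |[B_i,\sigma_i]|\le Cr_i|[\beta_i,\pi_i]| .
\]
Restricting to $D_{1/i}(x)$ gives $\mu_{U,1/i}(A_i,B_i)\le\exp(-cr_i/2)$ for large $i$. This contradicts \eqref{eq:contra}.
\end{proof}

For (a) we need the following lemma.

\begin{lemma}\label{lem:limit}
In the situation of Theorem \ref{th:cpt}, let $D$ be a small ball. Suppose that, in some trivializations over $D$, the connection forms $\alpha_i$ of $A_i$ converge weakly in $L^2(D)$ to $\alpha$. Then $A=d+\alpha$ has a non-zero parallel section in $L^2_1(D,\mathfrak g)$. Moreover $\nu=\sum_sn_s\pt{\nu_s}$ on all of $D$, with smooth closed forms $\nu_s$.
\end{lemma}

\begin{proof}
By \eqref{eq:apriori}, the $\beta_i$ are bounded in $L^\infty\cap L^2_1(D)$. A subsequence converges almost everywhere to some $\beta_\infty\in L^\infty\cap L^2_1(D,\Lambda^+\otimes\mathfrak g)$, which by (i) is commuting with spectrum $\nu$. On a small ball $D'\subset D\setminus Z$ we can write
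\begin{equation}\label{eq:betainf}
\beta_\infty=\ii\sum_s\nu_s\otimes\pi_s .
\end{equation}
The projections in (iii) converge boundedly and almost everywhere to the $\pi_s$. Passing to the weak limit in (iii) gives $d\pi_s+[\alpha,\pi_s]=0$ on $D'$.

Let $\mathcal F$ be the simply-connected manifold of ordered orthogonal decompositions of $\C^n$ with dimensions $n_s$. Let $\mathcal F'$ be its quotient by the free action permuting summands of equal dimension, and embed $\mathcal F'$ in a Euclidean space. The unordered family $\{\pi_s\}$ defines a locally $L^2_1$ map $D\setminus Z\to\mathcal F'$, whose derivative is bounded by $C|\alpha|$. Since $Z$ is closed and $\mathcal H^3(Z)=0$, almost every line parallel to a coordinate axis misses $Z$. So this map belongs to $L^2_1(D)$.

By a theorem of Bethuel and Chiron \cite{BC}, an $L^2_1$ map from a ball to a compact manifold has an $L^2_1$ lift to the universal cover. Let $(\tilde\pi_s)\in L^2_1(D,\mathcal F)$ be a lift of our map. On each $D'$, the functions $|\tilde\pi_s-\pi_t|^2$ are integer-valued and of class $L^2_1$, hence constant. So the two labellings differ there by a constant permutation.

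We may therefore take $\pi_s=\tilde\pi_s$ in \eqref{eq:betainf} on all of $D$, and $\nabla_A\pi_s=0$ on $D$. The forms $\nu_s=n_s^{-1}\langle\ii\pi_s,\beta_\infty\rangle$ are in $L^2_1(D)$ and are closed off $Z$. So they are closed on $D$, and smooth. Finally,
\[
\beta_\infty=\pr\beta_\infty=\sum_s\nu_s\otimes\pr(\ii\pi_s),
\]
and $\beta_\infty\not\equiv0$ by (ii). Hence one of the parallel sections $\pr(\ii\pi_s)$ is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(a), assuming Theorem \ref{th:cpt}]
If $r_i\to\infty$ along a subsequence, Lemma \ref{lem:limit} applies near every point of $U$ and shows that the limit is locally reducible. So $r_i$ is bounded. By \eqref{eq:apriori} and \eqref{eq:second}, $B_i$ and $F_{A_i}^+$ are bounded in $L^\infty$. The difference $\|F_{A_i}^-\|^2_{L^2}-\|F_{A_i}^+\|^2_{L^2}$ depends only on $P$, so $\|F_{A_i}\|_{L^2}$ is bounded. The last assertion is then Mares' theorem, recalled in the introduction.
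\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We have just seen one implication. Suppose that $\|F_{A_i}\|_{L^2}$ is bounded and $r_i\to\infty$. By Uhlenbeck's theorem \cite{Uh}, after passing to a subsequence, Lemma \ref{lem:limit} applies near every point outside a finite set $S$. By unique continuation, the germs of the forms $\nu_s$ make up a covering of $X\setminus S$ of degree at most $n$. Punctured four-balls are simply-connected, so it extends to a covering of $X$. The tautological closed self-dual form on it is bounded, so it extends smoothly over the preimage of $S$. It is non-zero on some component, which therefore has $b^+>0$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{th:cpt}}\label{sec:cpt}

We begin with estimates for a single solution. Fix a small ball $D^*$, a frame of $\Lambda^+$ near its closure, and a commuting triple $T$ with orbit $\cO\subset V$. Put
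\[
h=\dist(\beta,\cO),
\]
a bounded Lipschitz function on $D^*$ with $|dh|\le C\sqrt e$. Constants $c,C>0$ may depend on the metric, $n$, the frame and $T$. They never depend on the bundle, on the solution or on $r$. The derivatives of the frame contribute errors $O(1)$ to $\nabla\beta$ and $O(\sqrt e)$ to $\nabla^*\nabla\beta$, by \eqref{eq:apriori}.

The first lemma writes $e$, up to a bounded error, as the divergence of a one-form which is small near $\cO$.

\begin{lemma}\label{lem:theta}
There is a smooth one-form $\Theta$ on $D^*$ with
\[
|\dv\Theta-e|\le C,\qquad |\Theta|\le Ch\sqrt e+C .
\]
Consequently, every Lipschitz function $\chi$ with compact support in $D^*$ satisfies
\begin{equation}\label{eq:cacc}
\int\chi^2e\le C\int\big(h^2|d\chi|^2+|\chi||d\chi|+\chi^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $\Omega_l(\beta,\xi)=\sum_{j,k}\epsilon_{jkl}\langle\beta_j,\xi_k\rangle$. Applying $J_j$ to $\cD\beta=0$ gives $(\nabla\beta)_j=\sum_{k,l}\epsilon_{jkl}J_l(\nabla\beta)_k$. Hence
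\[
\tfrac12d|\beta|^2=\sum_lJ_l\,\Omega_l(\beta,\nabla\beta).
\]
Let $\Pi$ be the nearest point projection onto $\cO$. Choose smooth invariant functions $f_l$ on $V$ which equal $\Omega_l(\Pi\beta,\beta)$ near $\cO$. For $\beta\in\cO$ and $\eta\in\mathfrak u(n)$,
\[
\Omega_l([\eta,\beta],\beta)=\sum_{j,k}\epsilon_{jkl}\langle\eta,[\beta_j,\beta_k]\rangle=0 .
\]
So the derivative $f_l'(\beta)$ equals $\Omega_l(\beta,\cdot)$ on $\cO$. It follows that $|f_l'(\beta)-\Omega_l(\beta,\cdot)|\le C\dist(\beta,\cO)$ whenever $|\beta|\le M$. Now define
\[
\Theta=\tfrac12d|\beta|^2-\cD\Big(\sum_lf_l(\beta)\,\omega_l\Big).
\]
By invariance, the second term is $\sum_lJ_l\,f_l'(\beta)(\nabla\beta)+O(1)$, which gives the bound on $\Theta$. That term is coclosed, so \eqref{eq:bochner} gives the bound on $\dv\Theta-e$. For \eqref{eq:cacc}, multiply by $\chi^2$, integrate by parts and use Young's inequality.
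\end{proof}

The second lemma says that $h^2$ is strongly subharmonic, up to a constant, where it is small.

\begin{lemma}\label{lem:u}
There are constants $\delta_0,K>0$ and a smooth function $u$ on $D^*$ such that
\[
ch^2\le u\le Ch^2,\qquad \Delta u\ge ce-C-Ke\,\mathbf 1_{\{h>\delta_0\}} .
\]
\end{lemma}

\begin{proof}
Let $\Psi$ be a smooth invariant function on $V$ which equals $\dist(\cdot,\cO)^2$ near $\cO$ and is positive off $\cO$. Put $u=\Psi(\beta)$. By invariance and \eqref{eq:second},
\begin{equation}\label{eq:chain}
\Delta u=\sum_{\kappa=1}^4\Psi''(\nabla_\kappa\beta,\nabla_\kappa\beta)+r^2\Psi'(\cN(\beta))+O(\sqrt e),
\end{equation}
where $\kappa$ runs over an orthonormal basis of $T_xX$. Differentiating the constant function $t\mapsto\Psi(\exp(t\ad\beta_j)\beta)$ twice gives
\[
\Psi'(\cN(\beta))=\sum_j\Psi''([\beta_j,\beta],[\beta_j,\beta])=O(q(\beta)).
\]
Hence $|\Delta u|\le Ce$ everywhere. It remains to treat points where $h\le\delta_0$, with $\delta_0$ small. After conjugation we have $\beta=T+y$ at such a point, where $|y|=h$ and $y$ is normal to $\cO$. Normality means $\sum_l[T_l,y_l]=0$.

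At $T$, the Hessian $\Psi''$ is twice the squared norm of the component normal to $\cO$. By \eqref{eq:alg1}, no non-zero $\xi\in T^*_xX\otimes V$ with $\sum_lJ_l\xi_l=0$ is tangent to $\cO$ at $T$. So $\sum_\kappa\Psi''(\xi_\kappa,\xi_\kappa)$ is positive definite on the space of such $\xi$, and this persists near $T$. Thus the first term of \eqref{eq:chain} is at least $c|\nabla\beta|^2$.

For the second term, put $L=L_Ty$ and $Q_{jk}=[y_j,y_k]$, so that $q(T+ty)=|tL+t^2Q|^2$. Then
\[
\Psi'(\cN(\beta))=2\langle y,\cN(\beta)\rangle=\frac12\frac{d}{dt}\Big|_{t=1}q(T+ty)=\langle L+Q,L+2Q\rangle .
\]
Let $\mathfrak l$ be the centralizer of $T$, and use superscripts $\parallel$ and $\perp$ for the components in $\mathfrak l$ and $\mathfrak l^\perp$. We have $L=L^\perp$, and $|L|\ge c|y^\perp|$ by \eqref{eq:alg2}. As $\mathfrak l$ is a subalgebra, $|Q^\perp|\le C|y||y^\perp|\le|L|/4$ for small $\delta_0$. Therefore
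\[
\langle L+Q,L+2Q\rangle\ge\tfrac12|L+Q^\perp|^2+2|Q^\parallel|^2\ge\tfrac12q(\beta).
\]
Absorbing the error in \eqref{eq:chain} gives $\Delta u\ge ce-C$ where $h\le\delta_0$.
\end{proof}

We now use $\Theta$ to cancel the negative term in Lemma \ref{lem:u}.

\begin{proposition}\label{prop:eps}
There are $\varepsilon_0,C>0$ with the following property. If $D_{4\rho_0}(x)\subset D^*$ and
\[
\varepsilon:=\rho_0+\rho_0^{-4}\int_{D_{4\rho_0}(x)}h^2\le\varepsilon_0,
\]
then $h^2\le C\varepsilon$ on $D_{\rho_0}(x)$.
\end{proposition}

\begin{proof}
\underline{Step 1}: For $\eta>0$, put $\delta_1=\delta_0\exp(-1/\eta)$ and $w=\min\{1,\eta\log_+(h/\delta_1)\}$. Then $w=1$ where $h\ge\delta_0$, and $w=0$ where $h\le\delta_1$. Also $|dw|\le C\eta h^{-1}\sqrt e\,\mathbf 1_{\{h>\delta_1\}}$ almost everywhere. By Lemma \ref{lem:theta},
\[
\dv(w\Theta)\ge we-C\eta e-C_\eta ,
\]
with $C$ independent of $\eta$. Fix $\eta$ small and put $Y=Kw\Theta$. Adding Lemma \ref{lem:u}, we obtain
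\begin{equation}\label{eq:Y}
\Delta u+\dv Y\ge ce-C,\qquad |Y|\le C\sqrt e\;\mathbf 1_{\{h>\delta_1\}} .
\end{equation}

\underline{Step 2}: Fix $y\in D_{\rho_0}(x)$, write $D_\rho=D_\rho(y)$, and put
\[
\Phi(\rho)=\rho^{-4}\int_{D_\rho}u,\qquad \cE(\rho)=\rho^{-2}\int_{D_\rho}e .
\]
We have $\Phi\le C\varepsilon$ on $[\rho_0/2,2\rho_0]$. By \eqref{eq:cacc},
\begin{equation}\label{eq:EPhi}
\cE(\rho)\le C(\Phi(2\rho)+\rho)\qquad(\rho\le\rho_0).
\end{equation}
Let $\psi=\frac12(\rho^2-\dist(y,\cdot)^2)$, so that $\Delta\psi=-4+O(\rho^2)$ on $D_\rho$. Green's formula gives $\rho\Phi'(\rho)=\rho^{-4}\int_{D_\rho}\psi\Delta u+O(\rho^2)$. Using \eqref{eq:Y} and integrating by parts, we find
\begin{equation}\label{eq:mono}
\rho\Phi'(\rho)\ge c\,\cE(\rho/2)-C\rho^{-3}\int_{D_\rho}|Y|-C\rho^2 .
\end{equation}

\underline{Step 3}: Let $\tau>0$ be a small constant, fixed below, and take $\varepsilon_0\le\tau$. Suppose that $\Phi\le\tau$ on $[\rho_1,2\rho_0]$ for some $\rho_1\in(0,\rho_0]$, and let $\rho\in[\rho_1,\rho_0]$. Then $\cE(\rho)\le C\tau$ by \eqref{eq:EPhi}. The mean $\bar h$ of $h$ over $D_\rho$ is at most $C\sqrt\tau\le\delta_1/2$. By the Sobolev--Poincar\'e inequality,
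\[
\operatorname{vol}\big(D_\rho\cap\{h>\delta_1\}\big)\le C\int_{D_\rho}|h-\bar h|^4\le C\rho^4\cE(\rho)^2 .
\]
The Cauchy--Schwarz inequality then gives
\[
\rho^{-3}\int_{D_\rho}|Y|\le C\cE(\rho)^{3/2}\le C\sqrt\tau\,\cE(\rho).
\]
Insert this in \eqref{eq:mono} and integrate against $d\rho/\rho$:
\[
\Phi(\rho_0)-\Phi(\rho_1)\ge c\int_{\rho_1/2}^{\rho_0/2}\cE\,\frac{d\rho}\rho-C\sqrt\tau\int_{\rho_1}^{\rho_0}\cE\,\frac{d\rho}\rho-C\rho_0^2 .
\]
Fix $\tau$ so that $C\sqrt\tau\le c$. The first integral absorbs the second, except for the part over $[\rho_0/2,\rho_0]$, where $\cE\le C\varepsilon$ by \eqref{eq:EPhi}. Thus $\Phi(\rho_1)\le C\varepsilon$.

Choose $\varepsilon_0$ so that $C\varepsilon_0\le\tau/2$. By continuity in $\rho_1$, the bound $\Phi\le C\varepsilon$ holds on all of $(0,\rho_0]$. Letting $\rho\to0$ gives $u(y)\le C\varepsilon$.
\end{proof}

We return to the sequence of Theorem \ref{th:cpt}, and write $e_i$ for the corresponding densities.

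\begin{proposition}\label{prop:unif}
A subsequence of $\beta_i$ converges uniformly, in the sense of (i), to a continuous $n$-valued form $\nu$ of class $L^2_1$, with $\|\nu\|_{L^2}=1$.
\end{proposition}

\begin{proof}
Cover $X$ by finitely many framed balls. For $S\in V$, let $h_S$ be the distance to the orbit of $S$. The functions $h_S(\beta_i)$ are bounded, and $|dh_S(\beta_i)|\le C\sqrt{e_i}$ with $C$ independent of $S$. Pass to a subsequence such that $\sqrt{e_i}$ converges weakly in $L^2$ to some $\ell$, and such that $h_S(\beta_i)$ converges almost everywhere for all $S$ in a countable dense set.

These functions separate orbits, and bounded sets of orbits are precompact. So the orbit of $\beta_i(x)$ converges, for almost every $x$, to an orbit $\nu(x)$. It is commuting, because $\int q(\beta_i)\le Mr_i^{-2}$. Moreover $|dh_S(\nu)|\le C\ell$ for all $S$. Thus $\nu$ is an $n$-valued form of class $L^2_1$, and $\|\nu\|_{L^2}=1$.

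Fix any $x\in X$. By \eqref{eq:apriori} and lower semicontinuity, $\dist(x,\cdot)^{-2}\ell^2$ is integrable. Hence $\rho^{-2}\int_{D_{4\rho}(x)}\ell^2\to0$ as $\rho\to0$. So the Dirichlet integrals of the functions $h_S(\nu)$, rescaled from $D_{4\rho}(x)$ to a ball of fixed size, tend to zero. By the compactness argument just used, there are $\rho_k\to0$ along which the rescalings of $\nu$ converge almost everywhere to the orbit of a constant commuting triple $T$. Therefore
\[
\lim_{k\to\infty}\lim_{i\to\infty}\rho_k^{-4}\int_{D_{4\rho_k}(x)}h_T(\beta_i)^2=0 .
\]
Proposition \ref{prop:eps} now gives
\[
\lim_{k\to\infty}\limsup_{i\to\infty}\sup_{D_{\rho_k}(x)}h_T(\beta_i)=0 .
\]
In particular, the essential oscillation of $\nu$ vanishes at every point. So $\nu$ has a continuous representative, whose value at $x$ is the orbit of $T$. The last display and the compactness of $X$ give uniform convergence.
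\end{proof}

\begin{proposition}\label{prop:exp}
Assertion (iii) holds for this subsequence.
\end{proposition}

\begin{proof}
Let $T$ represent $\nu(x)$. If $p$ is its only eigenvalue, then $\pi_i=1$ and there is nothing to prove. Otherwise, let $\gamma$ be the distance from $p$ to the other eigenvalues. Let $\delta>0$ be a small constant, fixed below. By Proposition \ref{prop:unif}, there is a ball $D=D_\rho(x)$ on which $h\le\delta$ for large $i$. We drop the index $i$.

Use $\pi=\pi_p(\beta)$ to split $\beta=\beta^0+b$ and $\nabla=\nabla^0+[a,\cdot]$, where $\nabla^0\pi=0$ and $a$ is odd. Then $|b|=|[\beta,\pi]|$ and $|a|=|\nabla\pi|\le C\sqrt e$. At any given point we may conjugate so that $\pi=\pi_p(T)$ and $|\beta^0-T|+|b|\le C\delta$.

\underline{Step 1}: The odd and even parts of $\nabla\beta$ are $\nabla^0b+[a,\beta^0]$ and $\nabla^0\beta^0+[a,b]$. The odd part of $\cD\beta=0$ reads
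\[
\sum_lJ_l[a,\beta^0_l]=-\sum_lJ_l(\nabla^0b)_l .
\]
By \eqref{eq:alg1}, the left side has norm at least $(\gamma-C\delta)|a|$. So, for small $\delta$,
\begin{equation}\label{eq:a}
|a|\le C|\nabla^0b| .
\end{equation}
Differentiating \eqref{eq:slice} gives
\[
\langle[a,\beta^0],\nabla^0b\rangle=-\Big\langle a,\sum_l[(\nabla^0\beta^0)_l,b_l]\Big\rangle=O\big(|a||b|\sqrt e\big).
\]
Since $\nabla b=\nabla^0b+[a,b]$, with $[a,b]$ even, we obtain
\begin{equation}\label{eq:grad}
\langle\nabla\beta,\nabla b\rangle\ge|\nabla^0b|^2-C|a||b|\sqrt e\ge\tfrac12|\nabla^0b|^2-C|b|^2e .
\end{equation}

\underline{Step 2}: Put $H_{jk}=[\beta_j^0,\beta_k^0]$ and $Q_{jk}=[b_j,b_k]$. By parity, $q(\beta^0+tb)=t^2|L_{\beta^0}b|^2+|H+t^2Q|^2$. Differentiating at $t=1$ gives
\[
\langle\cN(\beta),b\rangle=\tfrac12|L_{\beta^0}b|^2+\langle H+Q,Q\rangle .
\]
Here $|H+Q|\le C\delta$ and $|Q|\le C|b|^2$. Replacing $\beta^0$ by $T$, and using \eqref{eq:alg2} and \eqref{eq:slice}, we get
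\begin{equation}\label{eq:pot}
\langle\cN(\beta),b\rangle\ge(\gamma^2-C\delta)|b|^2\ge\tfrac12\gamma^2|b|^2 .
\end{equation}

\underline{Step 3}: Let $\chi$ be Lipschitz and vanish outside $D$. Pair the second order equation in \eqref{eq:second} with $\chi^2b$ and integrate by parts. The term containing $d\chi$ involves only the odd part of $\nabla\beta$, which is $O(|\nabla^0b|)$ by \eqref{eq:a}. Also $\langle\cR\beta,b\rangle=\langle\cR b,b\rangle$. So \eqref{eq:grad} and \eqref{eq:pot} give
\[
\int\chi^2\big(|\nabla^0b|^2+r^2|b|^2\big)\le C\int\big(|d\chi|^2+\chi^2e\big)|b|^2 .
\]
Next apply \eqref{eq:cacc} to the function $\chi|b|$, using $h\le\delta$ and $|d|b||\le|\nabla^0b|$:
\[
\int\chi^2|b|^2e\le C\delta^2\int\big(\chi^2|\nabla^0b|^2+|d\chi|^2|b|^2\big)+C_\delta\int\chi^2|b|^2 ,
\]
where $C$ is independent of $\delta$. Fix $\delta$ small and then take $r$ large. We conclude that
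\[
\int\chi^2\big(|\nabla^0b|^2+r^2|b|^2\big)\le C_1\int|d\chi|^2|b|^2 .
\]

\underline{Step 4}: We use an exponential weight, as in Agmon's method. Take $\chi=\exp(\lambda r\dist(\cdot,X\setminus D))-1$, with $\lambda^2=1/(4C_1)$. Then $C_1|d\chi|^2\le\frac12r^2(\chi^2+1)$, and so
\[
\int\chi^2\big(|\nabla^0b|^2+\tfrac12r^2|b|^2\big)\le Cr^2 .
\]
On $D_{\rho/2}(x)$ we have $\chi\ge\exp(\lambda r\rho/2)-1$. Together with \eqref{eq:a}, this proves (iii) on that ball.
\end{proof}

The regularity of $\nu$ will follow from two results. The first is proved in Appendix \ref{app:A}.

\begin{lemma}\label{lem:null}
Every $n$-valued form $v$ of class $L^2_1$ on $X$ satisfies
\[
\mathcal J(v):=\int_X\big(|\nabla v|^2+\langle\cR v,v\rangle\big)=\int_X|\cD v|^2 .
\]
\end{lemma}

The second is Stuvard's extension of Almgren's theory. The \emph{Jacobi functional} of a minimal submanifold is the second variation of its volume, and on multi-valued normal fields it is summed over the values.

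\begin{theorem}[{\cite[\S1.1]{St}}]\label{th:stuvard}
Let $X$ be a compact oriented minimal submanifold, of dimension $m\ge3$, of a closed smooth Riemannian manifold. Let $v$ be an $n$-valued $L^2_1$ section of the normal bundle over a Lipschitz open subset, which minimizes the Jacobi functional among sections with the same trace. Then $v$ is locally H\"older continuous. Outside a relatively closed set of Hausdorff dimension at most $m-2$, it is locally given by $n$ classical Jacobi fields, any two of which are either identical or everywhere distinct.
\end{theorem}

The next proposition completes the proof of Theorem \ref{th:cpt}.

\begin{proposition}
The form $\nu$ is H\"older continuous, and (ii) and (iv) hold.
\end{proposition}

\begin{proof}
\underline{Step 1}: Let $x,p,D,\pi_i$ be as in (iii). The forms $\theta_i=\langle\ii\pi_i,\beta_i\rangle$ converge uniformly on $D$ to the sum $\theta$ of those values of $\nu$ which are near $p$. By (iii),
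\begin{equation}\label{eq:thetai}
\nabla\theta_i-\langle\ii\pi_i,\nabla\beta_i\rangle\to0\quad\text{in }L^2(D).
\end{equation}
Hence $\cD\theta_i\to0$ in $L^2(D)$, and $\theta$ is smooth with $\cD\theta=0$. If $\nu$ is approximately differentiable at $x$, then the values equal to $p$ share one derivative, namely $\nabla\theta(x)$ divided by the multiplicity of $p$. Thus $\cD\nu=0$ almost everywhere. By Lemma \ref{lem:null}, $\mathcal J(\nu)=0$ and $\mathcal J\ge0$. Extending competitors by $\nu$, we see that $\nu$ minimizes $\mathcal J$ on every small ball among forms with the same trace.

\underline{Step 2}: We realize $\mathcal J$ as a Jacobi functional. Compactify $\Lambda^+$ to a bundle of three-spheres over $X$, and give it a smooth metric of the following form near the zero section. At $v\in\Lambda^+$, the horizontal and vertical spaces of $\nabla$ are orthogonal, the vertical space has the fibre metric, and the horizontal space has $1+\frac14\langle\cR v,v\rangle$ times the metric of $X$.

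The map $v\mapsto-v$ is an isometry near $X$, so $X$ is totally geodesic. Its normal bundle is $\Lambda^+$, with the connection $\nabla$. For a smooth section $v$, the graph of $tv$ has volume $\operatorname{vol}(X)+\frac12t^2\mathcal J(v)+O(t^3)$. So $\mathcal J$ is the Jacobi functional.

Theorem \ref{th:stuvard} now gives the H\"older continuity, the set $Z$ and the local decomposition. The forms $\nu_s$ are closed by Step 1. Since $\mathcal H^3(Z)=0$, the set $X\setminus Z$ is connected, so the multiplicities are constant. If $\nu$ vanished on an open set, it would be a single closed self-dual form on $X\setminus Z$, counted $n$ times. It would then vanish everywhere by unique continuation, contradicting $\|\nu\|_{L^2}=1$. This proves (ii).

\underline{Step 3}: Integrating \eqref{eq:bochner}, and using uniform convergence and $\mathcal J(\nu)=0$, we get
\begin{equation}\label{eq:energy}
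\int_X\big(|\nabla\beta_i|^2+r_i^2q(\beta_i)\big)\longrightarrow-\int_X\langle\cR\nu,\nu\rangle=\int_X|\nabla\nu|^2 .
\end{equation}
On a small ball $D\subset X\setminus Z$, let $\pi_{i,s}$ and $\theta_{i,s}$ correspond to the value $\nu_s$. Then $|\pi_{i,s}|^2=n_s$, $\theta_{i,s}\to n_s\nu_s$, and $\langle\pi_{i,s},\pi_{i,t}\rangle\to0$ uniformly for $s\ne t$. By \eqref{eq:thetai} and Bessel's inequality,
\[
\int_D|\nabla\nu|^2\le\liminf_i\int_D\sum_sn_s^{-1}|\nabla\theta_{i,s}|^2\le\liminf_i\int_D|\nabla\beta_i|^2 .
\]
Countably many disjoint such balls cover almost all of $X$, so the inequality between the outer terms also holds on $X$. With \eqref{eq:energy}, this gives $\int|\nabla\beta_i|^2\to\int|\nabla\nu|^2$ and $r_i^2\int q(\beta_i)\to0$. By \eqref{eq:second}, this is (iv).
\end{proof}

\appendix

\section{The Weitzenb\"ock identity for multi-valued forms}\label{app:A}

We prove Lemma \ref{lem:null}. Put $I(v)=|\nabla v|^2+\langle\cR v,v\rangle-|\cD v|^2$. For a smooth single-valued form, $\cD^*\cD=\nabla^*\nabla+\cR$ gives
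\begin{equation}\label{eq:div}
I(v)=\dv W(v,\nabla v),
\end{equation}
where $W$ is a fixed bilinear bundle map. It suffices to show that \eqref{eq:div} holds in the sense of distributions for $n$-valued forms, with $I$ and $W$ summed over the values. This is a local statement.

\underline{Step 1}: Suppose that $v$ is Lipschitz. We use induction on $n$, the case $n=1$ following by mollification. Write each value as the mean of the values plus a remainder. Both sides of \eqref{eq:div} are quadratic, and the cross terms vanish because the remainders sum to zero. So we may assume that the mean is zero.

Near a point where $|v|\ne0$, the values are then not all equal, and $v$ splits into two Lipschitz forms with fewer values. By induction, \eqref{eq:div} holds on $\{|v|>0\}$. Let $\zeta$ be a smooth function which is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Given a test function $\phi$, test \eqref{eq:div} with $\phi\,\zeta(|v|/\varepsilon)$. Since $|W|\le C|v||\nabla v|$, the term containing $\zeta'$ is bounded by
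\[
C\int_{\{0<|v|<2\varepsilon\}}|\nabla v|^2 ,
\]
which tends to zero with $\varepsilon$. Both $I$ and $W$ vanish almost everywhere on $\{|v|=0\}$. So \eqref{eq:div} holds against $\phi$.

\underline{Step 2}: For general $v$, let $v^\lambda$ be the Lipschitz approximations recalled in Section \ref{sec:eq}. The forms $v$ and $v^\lambda$, and their derivatives, agree almost everywhere outside a set of measure $o(\lambda^{-2})$. On that set, $|v^\lambda|+|\nabla v^\lambda|\le C\lambda$ for large $\lambda$. Hence $I(v^\lambda)\to I(v)$ and $W(v^\lambda,\nabla v^\lambda)\to W(v,\nabla v)$ in $L^1$, and \eqref{eq:div} passes to the limit. \qed

\section{Optimality of the logarithm}\label{app:B}

We prove Theorem \ref{th:main}(c). Let $\Sigma$ be a closed Riemann surface of genus at least two, with a conformal metric. Let $\psi\ne0$ be a holomorphic quadratic differential, with zeros $z_j$ listed with multiplicity. For $t\ge1$, consider the stable Higgs bundle
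\[
K_\Sigma^{1/2}\oplus K_\Sigma^{-1/2},\qquad \varphi_t=t\begin{pmatrix}0&\psi\\1&0\end{pmatrix}.
\]
By \cite{Hi}, it carries a diagonal Hermitian metric solving Hitchin's equations. Let $X=\Sigma\times T^2$, with $w$ a flat complex coordinate on the torus. The pull-back $A_t$ of the Chern connection, together with a fixed constant multiple $B_t$ of $\varphi_t\wedge dw-\varphi_t^*\wedge d\bar w$, solves \eqref{VW}.

Let $f_1$ and $f_2$ be the squared norms of the lower and upper entries of $\varphi_t$, so that $f_1f_2=t^4|\psi|^2$. Put $v=\log(f_1/f_2)$. Hitchin's equations and the Poincar\'e--Lelong formula give
\begin{equation}\label{eq:hit}
-\Delta v+c_2(f_1-f_2)=4\pi\sum_j\delta_{z_j},\qquad |F_{A_t}^+|=c_3|f_1-f_2|,
\end{equation}
with universal constants $c_2,c_3>0$.

Since $v\to+\infty$ at the $z_j$, the minimum principle gives $v\ge0$. So $f_2\le t^2|\psi|\le f_1$. By \eqref{eq:hit}, $\int_\Sigma(f_1-f_2)$ is independent of $t$. Hence $\|B_t\|_{L^2}$ is comparable to $t$, and by \eqref{eq:apriori} so is $\|B_t\|_{L^\infty}$. In particular
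\[
f_1-f_2=f_1(1-\exp(-v))\le Ct^2v .
\]
Thus $(-\Delta+Ct^2)v\ge4\pi\delta_{z_1}$. The heat kernel $H_s$ of $\Sigma$ satisfies $H_s\ge c\exp(-C/s)$ for $0<s\le2$. Writing the Green's function of $-\Delta+Ct^2$ in terms of $H_s$, we get
\[
v\ge4\pi\int_{1/t}^{2/t}\exp(-Ct^2s)\,H_s(\cdot,z_1)\,ds\ge\exp(-C't).
\]
It follows that $|F_{A_t}^+|\ge|\psi|\exp(-C''t)$. So $\|F^+_{A_t}\|_{L^2(D)}\ge c_\rho\exp(-C''t)$ for every ball $D\subset X$ of radius $\rho$.

Finally, let $\sigma$ be a unit vector in $\mathfrak{su}(2)$. The components of $B_t$ along $\sigma$ commute with each other, and the remaining components are bounded by $C|[B_t,\sigma]|$. Hence $|F_{A_t}^+|\le C|B_t||[B_t,\sigma]|$. Therefore
\[
\mu_{U,\rho}(A_t,B_t)\ge c_\rho'\,t^{-1}\exp(-C''t)
\]
for every $U$ and every small $\rho$. Since $\|B_t\|_{L^\infty}\ge ct$, this proves (c). \qed

\end{document}
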